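# The De Concini–Kac–Procesi conjecture for quantum symmetric pairs, and its failure at bad primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song and Zhang conjectured that the dimension of a simple module over an ıquantum group at an odd $\ell$-th root of unity is divisible by $\ell^d$, where $2d$ is the dimension of the associated symplectic leaf. For the trivial involution this is the De Concini–Kac–Procesi conjecture. We prove the conjecture for all quantum symmetric pairs of finite type and all good $\ell$. In classical types this includes every odd $\ell$. We also show that the De Concini–Kac–Procesi conjecture is false whenever $\ell$ is not good.

## 1. Introduction

Let $\mathfrak g$ be a complex semisimple Lie algebra with simple roots $\alpha_i$, and let $G$ be its simply connected group. Let $\theta$ be the involution attached to a Satake diagram, and put $\mathfrak k=\mathfrak g^\theta$. Throughout, $\ell>1$ is odd and prime to the integers $(\alpha_i,\alpha_i)/2$, and $v$ is a primitive $\ell$-th root of unity.

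Let $U^\imath_v\subset U_v$ be the simply connected quantum symmetric pair at $v$, in De Concini–Kac form. By [SZ2], $U^\imath_v$ is finite over a central subalgebra $\mathbb C[\mathcal X]$, where $\mathcal X$ is a Poisson variety with a map $\varphi:\mathcal X\to G$. For $x\in\mathcal X$ let $U^\imath_{v,x}$ be the fibre algebra, and put
$$\mathcal C_x=\{g\varphi(x)\theta(g)^{-1}:g\in G\},\qquad d(x)=\tfrac12(\dim\mathcal C_x-\dim\mathfrak g+\dim\mathfrak k).$$

**Conjecture** (Song–Zhang [SZ2, Conjecture 7.6]). *The dimension of every simple $U^\imath_{v,x}$-module is divisible by $\ell^{d(x)}$.*

For $\theta=\mathrm{id}$ we have $U^\imath_v=U_v$, and this is the De Concini–Kac–Procesi (DKP) conjecture [DKP1, Conjecture 6.8].

### Previous results

For general $\theta$, Song and Zhang proved the conjecture when $\mathcal C_x$ has maximal dimension [SZ2, Theorem 7.1].

For $\theta=\mathrm{id}$, regular classes were treated in [DKP2] and spherical classes in [CCC]. Kremnizer [K] treated unipotent classes, by an argument that uses that $\ell$ is a prime larger than the Coxeter number. The strongest result is Sevostyanov's [Se]. It covers all classes, under additional arithmetic conditions on $\ell$. Carnovale and Simion [CS, §4] describe the range of his method as $\gcd(\ell,n!)=1$ in types $A_n,B_n,C_n,D_n,E_n$, and $\gcd(\ell,6)=1$ in types $F_4,G_2$.

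### New results

For simple $\mathfrak g$ put
$$c_{\mathfrak g}=\begin{cases}1&\text{in types }A,B,C,D,G_2,\\ 3&\text{in types }F_4,E_6,E_7,\\ 45&\text{in type }E_8,\end{cases}$$
and in general take the product over the simple factors. Call $\ell$ *good* if it is prime to $c_{\mathfrak g}$. Under our standing assumption, this means that no bad prime of $\mathfrak g$ divides $\ell$.

**Theorem A.** *For every $\theta$, every $x\in\mathcal X$ and every finite-dimensional $U^\imath_{v,x}$-module $V$, the number $\ell^{d(x)}$ divides $c_{\mathfrak g}\dim V$. In particular, the Song–Zhang conjecture holds for all good $\ell$.*

**Theorem B.** *If $\ell$ is not good, then $U_v$ has a simple module, with associated conjugacy class $\mathcal O$, whose dimension is not divisible by $\ell^{\dim\mathcal O/2}$.*

**Corollary.** *The DKP conjecture holds for $(\mathfrak g,\ell)$ if and only if $\ell$ is good.*

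The orders in Theorem B lie outside the ranges of [K] and [Se] described above. For $\theta\ne\mathrm{id}$ and $\ell$ not good, we do not decide for which pairs the factor $c_{\mathfrak g}$ can be dropped.

### Method

The starting point is the key idea of Lu–Yang–Zhang [LYZ]: the root vectors of an ıquantum group, built from relative braid group symmetries, have Lusztig's root vectors as leading terms. This degenerates $U^\imath_v$ to a twisted polynomial algebra. Such degenerations were used for generic representations in [DK, DKP2, SZ2].

To treat an arbitrary leaf, one must show that the Poisson rank does not drop when the leaf degenerates. We deduce this from the fact that the symplectic form is a combination of forms $d\log f\wedge d\log g$ (§§4–5). A lattice computation then controls the rank modulo $\ell$ (§6). Theorem B is proved in §7 by specializing a small highest weight module and comparing multiplicities.

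## 2. Notation and quoted results

Let $\Phi\supset\Phi^+$, $Q$, $P$, $W$ denote the roots, the positive roots, the root and weight lattices, and the Weyl group. Let $B^\pm=TN^\pm$ be opposite Borel subgroups. The Satake diagram is $(I=I_\circ\sqcup I_\bullet,\tau)$. On $P$ we have $\theta=-w_\bullet\tau$, an isometry that fixes the subsystem $\Phi_\bullet$ spanned by $I_\bullet$ pointwise.

We use the conventions and parameters of [SZ2, §2]. Let $R$ be the localization of $\mathbb C[q^{\pm1/2}]$ denoted there by $\mathcal A'$, and let $U^\imath_R\subset U_R$ be the De Concini–Kac–Procesi forms. Setting $q^{1/2}=1$ gives commutative Poisson algebras $U^\imath_1\subset U_1$, with bracket induced by $[a,b]/(2(q^{1/2}-1))$. Sending $q^{1/2}$ to the $\ell$-th root of unity with square $v$ gives $U^\imath_v\subset U_v$. Root vectors $E_\beta,F_\beta$ are taken for a reduced expression of $w_0$ as in [LYZ].

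We use the following four results.

**(F1)** [DK, §1.7], [DP, §§10, 12]. The ordered monomials in $F_\beta,E_\beta$ ($\beta\in\Phi^+$) and $K_\mu$ ($\mu\in P$) form an $R$-basis of $U_R$. One can give the $F_\beta,E_\beta$ positive integer degrees, and the $K_\mu$ degree $0$, so that this basis defines an algebra filtration. The associated graded algebra is a twisted polynomial algebra over $R[P]$, with
$$K_\mu E_\beta=q^{(\mu,\beta)}E_\beta K_\mu,\qquad K_\mu F_\beta=q^{-(\mu,\beta)}F_\beta K_\mu,\qquad E_\beta F_\gamma=F_\gamma E_\beta.$$
In it, $F_\beta F_\gamma=q^{(\beta,\gamma)}F_\gamma F_\beta$ when $\beta$ precedes $\gamma$ in a suitable total order, and likewise for the $E$'s. (The cited filtration is lexicographic. The straightening relations involve only finitely many inequalities, so it can be replaced by positive integer degrees.)

**(F2)** [DKP1], [DP, §§12, 19]; see also [So, §2], [SZ2, §2]. Let
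$$G^*=\{(n_+h,h^{-1}n_-):n_\pm\in N^\pm,\ h\in T\}$$
be the dual Poisson–Lie group. Then $U_1\cong\mathbb C[G^*]$ as Poisson algebras. The $E_\beta$ and $F_\beta$ become $T$-homogeneous coordinates on $N^+$ and $N^-$, and $K_\mu$ becomes $\mu(h)$. There is an embedding $\mathrm{Fr}$ of $U_1$ into the centre of $U_v$ with
$$E_\beta\mapsto\pm E_\beta^\ell,\qquad F_\beta\mapsto\pm F_\beta^\ell,\qquad K_\mu\mapsto K_\mu^\ell.$$

**(F3)** [LYZ, §4], [SZ1, Theorem 3.11]; see also [SZ2, §2.2]. There are elements $B_\beta\in U^\imath_R$ ($\beta\in\Phi^+$) with leading term $F_\beta$. The ordered monomials in the $B_\beta$, the $E_\gamma$ ($\gamma\in\Phi^+_\bullet$) and the $K_\mu$ ($\mu\in P^\theta$) form an $R$-basis of $U^\imath_R$.

Here the other terms of $B_\beta$ have weights $-\beta+\nu$, where $\nu$ is a nonzero sum of positive roots. Since $B_\beta$ is an eigenvector for conjugation by the $K_\mu$ with $\mu\in P^\theta$, we have $\theta\nu=-\nu$. So $\nu$ involves a simple root from $I_\circ$.

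**(F4)** [So, Theorem 1], [SZ2, Theorems 1 and 3]. Let $G_\theta=\{(g,\theta g):g\in G\}$, let $K^\perp=(G_\theta\cap G^*)^\circ$, and let $\mathcal X=K^\perp\backslash G^*$. Then $U^\imath_1=\mathbb C[\mathcal X]$ as a Poisson subalgebra of $\mathbb C[G^*]$, and $\mathrm{Fr}(U^\imath_1)\subset U^\imath_v$. The map $\varphi$ is $[(u_1,u_2)]\mapsto\theta(u_1)^{-1}u_2$. If $\mathcal C_x=\mathcal C_y$, then $U^\imath_{v,x}\cong U^\imath_{v,y}$.

## 3. The degeneration

List the $B_\beta$ and $E_\gamma$ of (F3) as $X_1,\dots,X_m$. Let $X_{m+1},\dots,X_{m+r}$ be the $K_\mu$ for $\mu$ in a basis of $P^\theta$. Let $H$ be the alternating integer form on $\mathbb Z^m\oplus P^\theta$ whose entries $H_{ij}$ are the exponents in the relations of (F1) among the corresponding $F_\beta,E_\gamma,K_\mu$.

Let $z_i$ be the image of $X_i$ in $U^\imath_1$. Then
$$\mathbb C[\mathcal X]=\mathbb C[z_1,\dots,z_m,z_{m+1}^{\pm1},\dots,z_{m+r}^{\pm1}].$$

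The next proposition is a variant of the filtration in [SZ2]. We need it at $q=1$ and $q=v$ simultaneously.

**Proposition 3.1.** *There are integers $d_i$, positive for $i\le m$ and zero for $i>m$, such that the following hold when $X_i$ and $z_i$ are given degree $d_i$.*

1. *The ordered monomials define an algebra filtration of $U^\imath_v$. Its associated graded algebra is the twisted polynomial algebra on $x_1,\dots,x_m,x_{m+1}^{\pm1},\dots,x_{m+r}^{\pm1}$ with $x_ix_j=v^{H_{ij}}x_jx_i$.*
2. *$\mathrm{Fr}(z_i)$ has degree $\ell d_i$ and symbol $\pm x_i^\ell$.*
3. *$\{z_i,z_j\}=H_{ij}z_iz_j+(\text{terms of degree}<d_i+d_j)$.*

*Proof.* Grade $U_R$ by $|F_i|=1$ and $|E_i|=-1$ for $i\in I_\circ$, with all other generators in degree $0$. Add $C|\cdot|$ to the degrees in (F1), where $C$ is a positive integer. Since $|\cdot|$ is an algebra grading, we obtain a $\mathbb Z$-filtration with the same associated graded algebra.

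By (F3), every other term of $B_\beta$ has smaller $|\cdot|$ than $F_\beta$. So for large $C$ the symbol of each $B_\beta$ is that of $F_\beta$. Let $d_i$ be the degree of $X_i$. It is positive for $i\le m$, because $|F_\beta|\ge0$ and $|E_\gamma|=0$ for $\gamma\in\Phi^+_\bullet$.

The ordered monomials in the $X_i$ have distinct monomials as symbols, up to units. This remains true after specialization, which proves (1). The map $\mathrm{Fr}$ multiplies the degree of each PBW monomial of $U_1$ by $\ell$, which proves (2).

Finally, $X_iX_j-q^{H_{ij}}X_jX_i$ is an $R$-combination of ordered monomials of degree less than $d_i+d_j$. Its coefficients vanish at $q^{1/2}=1$, since $U_1$ is commutative. Dividing by $2(q^{1/2}-1)$ and specializing gives (3). ∎

For $S\subset\{1,\dots,m\}$ put $\Lambda_S=\mathbb Z^S\oplus P^\theta$. In a suitable basis, $H|_{\Lambda_S}$ is the sum of a zero form and blocks
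$$\begin{pmatrix}0&h_i\\-h_i&0\end{pmatrix},\qquad h_i>0,\quad 1\le i\le e_S.$$
The quantum torus on $\Lambda_S$ is then the tensor product of a commutative algebra and rank two quantum tori with parameters $v^{h_i}$. Hence each of its simple modules has dimension
$$D_S=\prod_{i=1}^{e_S}\frac{\ell}{\gcd(\ell,h_i)}.\tag{3.1}$$

## 4. A divisibility criterion

For a field $F\supset\mathbb C$, let $\Omega_{\log}(F)\subset\Omega^2_{F/\mathbb C}$ be the $\mathbb C$-span of the forms $d\log f\wedge d\log g$ with $f,g\in F^\times$.

Call an irreducible closed Poisson subvariety $Y\subset\mathcal X$ *logarithmic* if it is generically symplectic and its symplectic form lies in $\Omega_{\log}(F)$ for some finite extension $F$ of $\mathbb C(Y)$.

**Proposition 4.1.** *Let $Y$ be logarithmic of dimension $2d$. Suppose that $U^\imath_{v,y}$ has a module of dimension $n\ge1$ for all $y$ in a dense subset of $Y$. Then there is $S$ such that $e_S\ge d$ and $D_S$ divides $n$.*

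We use a standard lemma.

**Lemma 4.2.** *Let $Z$ be a finitely generated commutative $\mathbb C$-algebra, and let $A$ be a $Z$-algebra that is finite as a module. The set $\Sigma$ of closed points of $\operatorname{Spec}Z$ whose fibre algebra has an $n$-dimensional module is closed.*

*Proof.* The set $\Sigma$ is the image of the variety of homomorphisms $A\to M_n(\mathbb C)$ that send $Z$ to scalars. Suppose $y\in\overline\Sigma\setminus\Sigma$. Then this variety contains an irreducible curve whose image has $y$ in its closure.

Let $K$ be the function field of the curve. We obtain a representation of $A$ on $K^n$, and a discrete valuation ring $O\subset K$ with residue field $\mathbb C$, such that $Z$ acts through a map $Z\to O$ centred at $y$. Since $A$ is finite over $Z$, the $O$-span of $A\cdot O^n$ is an $A$-stable lattice. Its reduction is an $n$-dimensional module over the fibre at $y$, a contradiction. ∎

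*Proof of Proposition 4.1.*

**Step 1: degenerating the modules.** Let $\tilde A=\bigoplus_{k\ge0}(U^\imath_v)_{\le k}\,t^k$ be the Rees algebra. Put $\tilde z_i=t^{\ell d_i}z_i$ and
$$\tilde Z=\mathbb C[t,\tilde z_1,\dots,\tilde z_m,\tilde z_{m+1}^{\pm1},\dots,\tilde z_{m+r}^{\pm1}].$$
By Proposition 3.1, $\mathrm{Fr}$ makes $\tilde A$ a $\tilde Z$-algebra, and $\tilde A/t\tilde A=\operatorname{gr}U^\imath_v$ is finite over $\tilde Z$. By the graded Nakayama lemma, so is $\tilde A$. Over $t\ne0$ its fibres are the algebras $U^\imath_{v,y}$.

Let $\tilde Y$ be the closure of $Y\times\mathbb C^\times$ in $\operatorname{Spec}\tilde Z$. By Lemma 4.2, every fibre of $\tilde A$ over $\tilde Y$ has an $n$-dimensional module.

The ring $\mathbb C[\tilde Y]$ is the image of $\tilde Z$ in $\mathbb C[Y][t]$, so $t$ is a nonzero nonunit in it. Hence $\tilde Y\cap\{t=0\}$ has an irreducible component $Y_0$ of dimension $2d$. Let $S$ be the set of $i\le m$ for which $\tilde z_i$ is not identically zero on $Y_0$.

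At a general point of $Y_0$ we get an $n$-dimensional $\operatorname{gr}U^\imath_v$-module on which $x_i^\ell$ is a nonzero scalar for all $i\in S$. It is therefore a module over the quantum torus on $\Lambda_S$. So $D_S$ divides $n$.

**Step 2: the rank does not drop.** Choose $J\subset S\cup\{m+1,\dots,m+r\}$ such that the $\tilde z_j$ ($j\in J$) form a transcendence basis of $\mathbb C(Y_0)$. Then $|J|=2d$. It suffices to show that the matrix $(H_{ij})_{i,j\in J}$ is nonsingular.

Let $\omega\in\Omega_{\log}(F)$ be the symplectic form of $Y$, with $F$ finite over $\mathbb C(Y)$. Choose a discrete valuation $\nu$ of $F(t)$ whose centre on $\tilde Y$ is $Y_0$. It is trivial on $k_0=\mathbb C(\tilde z_j:j\in J)$ and positive on $t$. Hence $t$ is transcendental over $k_0$, and $F(t)$ is finite over $k_0(t)$. In particular the $z_j$ ($j\in J$) form a transcendence basis of $F$.

The Puiseux field $\mathcal K=\bigcup_e\overline{k_0}((t^{1/e}))$ is algebraically closed. So there is a $k_0(t)$-embedding $F(t)\subset\mathcal K$ under which $\nu$ is proportional to the $t$-adic valuation.

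For $j\in J$, extend the derivation $\tilde z_j\,\partial/\partial\tilde z_j$ of $k_0$ to $\overline{k_0}$, and then coefficientwise to a derivation $\partial_j$ of $\mathcal K$. It does not lower the $t$-adic valuation. Thus $\partial_j(f)/f$ is integral, meaning that it has nonnegative valuation, for every $f\in\mathcal K^\times$. Since $\omega\in\Omega_{\log}(F)$, the matrix $(\omega(\partial_i,\partial_j))_{i,j\in J}$ is integral.

We have $\partial_iz_j=\delta_{ij}z_j$ for $i,j\in J$. So, on $F$, the $\partial_j$ form the basis dual to the $d\log z_j$. Therefore $(\omega(\partial_i,\partial_j))$ is, up to sign, the inverse of
$$\Pi=\left(\frac{\{z_i,z_j\}}{z_iz_j}\right)_{i,j\in J}.$$
By Proposition 3.1(3), $\Pi_{ij}-H_{ij}$ lies in $t\,\mathbb C[\tilde Y]/(\tilde z_i\tilde z_j)$, so it has positive valuation. Thus both $\Pi$ and $\Pi^{-1}$ are integral, and the reduction $(H_{ij})_{i,j\in J}$ of $\Pi$ is invertible. Hence $e_S\ge d$. ∎

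## 5. Symplectic leaves are logarithmic

Let $\kappa$ be the invariant form on $\mathfrak g$ that defines the Poisson structure of $G^*$. It is $\theta$-invariant. For $\mathfrak g$-valued one-forms $a,b$ write
$$\kappa(a\wedge b)(\zeta,\zeta')=\kappa(a(\zeta),b(\zeta'))-\kappa(a(\zeta'),b(\zeta)).$$
For a field $F\supset\mathbb C$ and $g,h\in G(F)$ put
$$(g|h)=\kappa(g^{-1}dg\wedge dh\,h^{-1})\in\Omega^2_{F/\mathbb C}.$$
This is the Polyakov–Wiegmann cocycle. Invariance of $\kappa$ gives $(g|h)+(gh|k)=(g|hk)+(h|k)$.

The next lemma is a differential-form version of the relation between central extensions and $K_2$ (Steinberg, Matsumoto, Brylinski–Deligne [BD]). The use of $K_2$ to describe symplectic forms of this kind goes back to Fock and Goncharov [FG].

**Lemma 5.1.** *There is a map $\eta:G(F)\to\Omega^2_{F/\mathbb C}/\Omega_{\log}(F)$ with*
$$(g|h)\equiv\eta(gh)-\eta(g)-\eta(h).$$
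*It vanishes on $B^\pm(F)$ and on $G(\mathbb C)$, and $\eta\circ\theta=\eta$.*

*Proof.* Let $\hat G$ be the central extension of $G(F)$ by $\Omega^2/\Omega_{\log}$ with product
$$(a,g)(b,h)=(a+b+(g|h),gh).$$
Write $\hat g=(0,g)$. We note two facts.

(a) The cocycle vanishes on any unipotent subgroup defined over $\mathbb C$, since $\kappa$ vanishes on its Lie algebra.

(b) If $n\in N_G(T)(F)$, then $n^{-1}dn$ and $dn\,n^{-1}$ are sums of terms $y\,d\log f$ with $y\in\operatorname{Lie}T$. So $(n|n')\equiv0$ for two such elements, and $(n|x)=(x|n)=0$ for $x\in N^\pm(F)$.

Let $x_\alpha$ be the root subgroups. Put $w_\alpha(s)=x_\alpha(s)x_{-\alpha}(-s^{-1})x_\alpha(s)$ and $h_\alpha(s)=w_\alpha(s)w_\alpha(-1)$. By Steinberg [St, §6], the group $G(F)$ is presented by the $x_\alpha(s)$ subject to the following relations:

- additivity in $s$, and the Chevalley commutator relations;
- $w_\alpha(s)x_\alpha(u)w_\alpha(s)^{-1}=x_{-\alpha}(-s^{-2}u)$;
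- $h_\alpha(s)h_\alpha(u)=h_\alpha(su)$.

The lifts $\hat x_\alpha(s)$ satisfy the first group of relations by (a). Next,
$$\hat x_\alpha(s)\hat x_{-\alpha}(-s^{-1})\hat x_\alpha(s)=\hat w_\alpha(s),$$
because a two-form built from functions of the single variable $s$ is zero. The remaining relations now follow from (b).

So there is a homomorphic section $g\mapsto(\eta(g),g)$ with $\eta(x_\alpha(s))=\eta(h_\alpha(s))=0$. By (a) and (b), $\eta$ vanishes on $N^\pm(F)$, $T(F)$ and $B^\pm(F)$. It vanishes on $G(\mathbb C)$, which is generated by root elements and on which the cocycle is zero. Finally, $\eta\circ\theta-\eta$ is a homomorphism from the perfect group $G(F)$ to an abelian group, so it is zero. ∎

**Proposition 5.2.** *For every $x\in\mathcal X$ there is a logarithmic subvariety $Y$ of dimension $2d(x)$ in which the points $y$ with $\mathcal C_y=\mathcal C_x$ are dense.*

*Proof.* Give $\mathfrak g\oplus\mathfrak g$ the form $\langle\,,\rangle=\kappa\oplus(-\kappa)$. Let $G_\Delta$ be the diagonal subgroup. The Lie algebras $\mathfrak g^*,\mathfrak g_\Delta,\mathfrak g_\theta$ of $G^*,G_\Delta,G_\theta$ are Lagrangian. We have $\mathfrak g\oplus\mathfrak g=\mathfrak g^*\oplus\mathfrak g_\Delta$, and we write $y=y_*+y_\Delta$ accordingly.

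The algebra $\mathfrak k^\perp=\operatorname{Lie}K^\perp$ is the annihilator of $\mathfrak k_\Delta$ in $\mathfrak g^*$ [So, §3.1]. Comparing dimensions gives $\mathfrak g_\theta=\mathfrak k_\Delta\oplus\mathfrak k^\perp$.

Identify $\xi\in\mathfrak g_\Delta$ with the covector $\langle\xi,du\,u^{-1}\rangle$ at $u\in G^*$. After rescaling $\kappa$, the standard formula for the Poisson–Lie structure of a Manin triple reads
$$\pi_u(\xi,\xi')=\big\langle(\mathrm{Ad}_u^{-1}\xi)_*,(\mathrm{Ad}_u^{-1}\xi')_\Delta\big\rangle.\tag{5.1}$$
So the Hamiltonian vector of $\xi$ is given by $u^{-1}du=(\mathrm{Ad}_u^{-1}\xi)_*$. The cotangent space of $\mathcal X$ at $[u]$ is $\mathfrak k_\Delta$.

**Parametrizing the leaf.** Write $x=[u_0]$. Let $\mathcal N$ be the connected component through $(1,u_0,1)$ of
$$\{(a,u,b)\in G_\theta\times G^*\times G_\Delta:\ au_0=ub\}.$$
Multiplication $G^*\times G_\Delta\to G\times G$ is étale. So $\mathcal N$ is étale over $G_\theta$, and hence smooth and irreducible. Define $f:\mathcal N\to\mathcal X$ by $f(a,u,b)=[u]$. If $b=(g,g)$, then $\varphi([u])=\theta(g)\varphi(x)g^{-1}$. Hence $\mathcal C_y=\mathcal C_x$ for all $y\in f(\mathcal N)$.

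Identify a tangent vector to $\mathcal N$ with $\zeta=da\,a^{-1}\in\mathfrak g_\theta$. Differentiating $au_0=ub$ gives
$$u^{-1}du=(\mathrm{Ad}_u^{-1}\zeta)_*,\qquad db\,b^{-1}=(\mathrm{Ad}_u^{-1}\zeta)_\Delta.\tag{5.2}$$
Thus $df$ kills $\mathfrak k^\perp$ and sends each $\xi\in\mathfrak k_\Delta$ to its Hamiltonian vector. So the image of $df$ is the image of the Poisson tensor of $\mathcal X$.

By (5.2), the kernel of $df$ is $\mathfrak k^\perp\oplus(\mathfrak g_\theta\cap\mathrm{Ad}_u\mathfrak g_\Delta)$. The second summand is isomorphic to $\{y\in\mathfrak g:\theta y=\mathrm{Ad}_{\varphi([u])}y\}$, which has dimension $\dim\mathfrak g-\dim\mathcal C_x$. So $f$ has constant rank $2d(x)$.

Put $Y=\overline{f(\mathcal N)}$. It has dimension $2d(x)$. Hamiltonian vectors at points of $f(\mathcal N)$ lie in the image of $df$, so $Y$ is a Poisson subvariety. By the rank computation it is generically symplectic. Let $\omega$ be its symplectic form.

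**Computing the form.** Define the cocycle $(\cdot|\cdot)$ on $G\times G$ using $\langle\,,\rangle$. For $\zeta,\zeta'\in\mathfrak g_\theta$ put $y=\mathrm{Ad}_u^{-1}\zeta$ and $y'=\mathrm{Ad}_u^{-1}\zeta'$. Since $\langle y,y'\rangle=0$, (5.2) gives
$$(u|b)(\zeta,\zeta')=\langle y_*,y'_\Delta\rangle-\langle y'_*,y_\Delta\rangle=2\langle y_*,y'_\Delta\rangle.$$
This vanishes if $\zeta'\in\mathfrak k^\perp$, and on $\mathfrak k_\Delta$ it is twice (5.1). Hence $(u|b)=\pm2f^*\omega$.

Apply Lemma 5.1 with $F=\mathbb C(\mathcal N)$, and put $\tilde\eta(g_1,g_2)=\eta(g_1)-\eta(g_2)$. Then $\tilde\eta$ vanishes on $G^*(F)$, $G_\Delta(F)$, $G_\theta(F)$ and on constant elements. Since $du_0=0$,
$$(u|b)\equiv\tilde\eta(ub)=\tilde\eta(au_0)\equiv(a|u_0)=0.$$
So $f^*\omega\in\Omega_{\log}(\mathbb C(\mathcal N))$.

Restrict this identity to a subvariety of dimension $2d(x)$ that passes through a general point of $\mathcal N$ and is transverse there to the fibre of $f$. Its function field is a finite extension of $\mathbb C(Y)$. So $Y$ is logarithmic. ∎

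## 6. Elementary divisors and the proof of Theorem A

**Proposition 6.1.** *Let $p$ be a prime dividing $\ell$. For every $S$, the $p$-part of $h_1\cdots h_{e_S}$ divides $c_{\mathfrak g}$.*

*Proof.* The form $H$ splits according to the $\theta$-orbits of simple factors, so we may assume that there is only one orbit.

Tensor all lattices with $O=\mathbb Z_{(p)}$, keeping their names. Then $2$ and all $(\beta,\beta)$ are units, and the pairing $P\times Q\to O$ is perfect. Write $P=P_+\oplus P_-$ and $Q=Q_+\oplus Q_-$ for the $\theta$-eigenspace decompositions. Put $\tilde Q=Q_+\oplus P_-$, so that $Q\subset\tilde Q\subset P$.

Let $\beta_1,\dots,\beta_a$ be the roots of the $B$'s indexed by $S$, and let $\beta_{a+1},\dots,\beta_b\in Q_+$ be the roots of the $E$'s. Order each family as in (F1), and replace the basis vectors of the first family by their negatives. Then $H$ is given by:

- $H(\mu,e_j)=(\mu,\beta_j)$ for $\mu\in P_+$;
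- $H(e_i,e_j)=(\beta_i,\beta_j)$ for $i<j$ in the same family;
- $H=0$ between the two families, and on $P_+\times P_+$.

Put $w=s_{\beta_b}\cdots s_{\beta_1}$ and $\sigma=\theta w$. For $\lambda\in P$,
$$(\sigma-1)\lambda=((w-1)\lambda)_+-((w+1)\lambda)_-\in\tilde Q.\tag{6.1}$$

**Step 1: for $k=\mathbb Z/p^N$, the radical of $H$ on $\Lambda_S\otimes k$ is isomorphic to the kernel of $\sigma-1:P\otimes k\to\tilde Q\otimes k$.**

Consider an element $\sum t_je_j+\mu$. Put $A=\sum_{j\le a}t_j\beta_j$ and $A'=\sum_{j>a}t_j\beta_j$ in $Q\otimes k$. In $P\otimes k$ put
$$\lambda=\mu-A,\qquad\lambda_j=\lambda+2\sum_{i\le j}t_i\beta_i.$$
Orthogonality to $P_+$ means that $(A+A')_+=0$.

For $j\le a$, orthogonality to $e_j$ means
$$(\lambda_{j-1}+t_j\beta_j,\beta_j)=0.\tag{6.2}$$
For $j>a$, the condition differs from (6.2) by the term $(A+A',\beta_j)$. This term vanishes when $(A+A')_+=0$, because $\beta_j\in Q_+$.

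Equation (6.2) says that $2t_j=-\langle\lambda_{j-1},\beta_j^\vee\rangle$. So these equations determine all $t_j$ from $\lambda$, and they give $\lambda_j=s_{\beta_j}\lambda_{j-1}$. Summing, we get $2(A+A')=(w-1)\lambda$, where $w-1$ is regarded as a map $P\otimes k\to Q\otimes k$.

The radical is therefore parametrized by those $\lambda\in P\otimes k$ for which $(A+A')_+=0$ and $\mu=\lambda+A$ lies in $P_+\otimes k$. Since $A'_-=0$, these two conditions read
$$((w-1)\lambda)_+=0\ \text{ in }Q_+\otimes k,\qquad((w+1)\lambda)_-=0\ \text{ in }P_-\otimes k.$$
By (6.1) this proves Step 1.

Put $C=\tilde Q/(1-\sigma)P$. Comparing the orders of the two kernels for all large $N$ gives
$$|C_{\rm tors}|=\big(p\text{-part of }h_1\cdots h_{e_S}\big)^2.\tag{6.3}$$

**Step 2: reduction to one simple factor.** Suppose that $\theta$ swaps two factors, so $P=P_1\oplus P_2$. The map $(y_1,y_2)\mapsto y_1+\sigma y_2$ from $P$ onto $P_1$ has kernel $(1-\sigma)P_2$. It sends $(1-\sigma)P$ onto $(1-\sigma^2)P_1$. It sends $\tilde Q=Q+P_-$ onto $Q_1$, because $\sigma\theta\in W$. So
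$$C\cong Q_1/(1-\sigma^2)P_1,\qquad\sigma^2\in W.$$
This is a module of the same kind for a simple factor with trivial involution. It therefore suffices to bound $C_{\rm tors}$ for simple $\mathfrak g$ and arbitrary $\sigma\in\theta W$.

**Step 3: classical types.** For a signed permutation $\sigma$, the module $O^n/(1-\sigma)O^n$ is free, since each cycle contributes $O$ or $O/2O=0$.

In types $B,C,D$ we have $P=Q=O^n$, and $\sigma$ is a signed permutation. (In type $D_4$ this holds in suitable coordinates, since $\theta^2=1$.) So $C$ is free.

In type $A_{n-1}$, $\sigma$ is a permutation or the negative of one.

- In the first case $P_-=(1-\theta)P\subset Q$, so $\tilde Q=Q$. The submodule $(1-\sigma)P$ consists of the vectors whose coordinates sum to zero on each cycle. So $C$ is free.
- In the second case $P_+=(1+\theta)P\subset Q$, so $\tilde Q=P=O^n/O(1,\dots,1)$. Since $(1,\dots,1)\in(1-\sigma)O^n$, we get $C=O^n/(1-\sigma)O^n$, which is free.

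**Step 4: exceptional types.** Let $L$ be the saturation of $(1-\sigma)P$ in $\tilde Q$. Then $C_{\rm tors}=L/(1-\sigma)P$ is a quotient of $L/(1-\sigma)L$.

The characteristic polynomial of $\sigma$ on $L$ is a product of cyclotomic polynomials of index greater than $1$. The value at $1$ of such a factor is prime to $p$ unless its index is a power of $p$. In that case the value is $p$ and the degree is at least $p-1$. So (6.3) gives
$$\operatorname{ord}_p(h_1\cdots h_{e_S})\le\left\lfloor\frac{\operatorname{rank}\mathfrak g}{2(p-1)}\right\rfloor.$$
For $p=3$, which does not occur in type $G_2$, the right side is $1$ in types $F_4,E_6,E_7$ and $2$ in type $E_8$. For $p=5$ it is $1$ in type $E_8$. In all other cases it is $0$. ∎

**Proof of Theorem A.** Let $V$ be a $U^\imath_{v,x}$-module of dimension $n\ge1$. Take $Y$ from Proposition 5.2. By (F4), the algebra $U^\imath_{v,y}$ has an $n$-dimensional module for all $y$ in a dense subset of $Y$. Proposition 4.1 gives $S$ with $e_S\ge d(x)$ and $D_S\mid n$. By (3.1) and Proposition 6.1, $\ell^{e_S}$ divides $c_{\mathfrak g}D_S$. Hence $\ell^{d(x)}$ divides $c_{\mathfrak g}n$. ∎

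## 7. Proof of Theorem B

Let $\theta=\mathrm{id}$, and suppose that $\ell$ is not good. Then there are a prime $p\mid\ell$ and a subdiagram $J$ of the Dynkin diagram such that $(J,p)$ is $(F_4,3)$, $(E_6,3)$ or $(E_8,5)$. Let $L_J$ be the corresponding Levi subgroup, and let $G_J$ be its derived group, with Lie algebra $\mathfrak g_J$ and roots $\Phi_J$. Fix a primitive $p$-th root of unity $\zeta$.

Exactly one node $j\in J$ has coefficient $p$ in the highest root of $\Phi_J$. Its fundamental coweight $\varpi_j^\vee$ lies in the coroot lattice of $\Phi_J$. So $s_0=\varpi_j^\vee(\zeta)\in G_J$ has order $p$. In the three cases,
$$\Psi=\{\alpha\in\Phi_J:\alpha(s_0)=1\}$$
has type $A_2+A_2$, $3A_2$ and $2A_4$ respectively. Put $\Psi^+=\Psi\cap\Phi^+$. The half-sums $\rho_\Psi$ and $\rho_\Psi^\vee$ of its roots and coroots lie in the root and coroot lattices, since $p$ is odd.

Choose $z$ in the centre of $L_J$ such that $\alpha(z)$ has infinite order for all $\alpha\notin\Phi_J$. Put
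$$s=s_0z,\qquad h=s^\ell=z^\ell,\qquad d=|\Phi^+\setminus\Psi|.$$
Then $\{\alpha\in\Phi:\alpha(s^2)=1\}=\Psi$, and $Z_G(h^2)=L_J$.

Finally choose a cocharacter $\xi$ of $T$, congruent to $\rho^\vee_\Psi$ modulo $p$, such that $a_\alpha=\langle\alpha,\xi\rangle$ is positive for all $\alpha\in\Phi^+$. Positive roots of $A_{p-1}$ have heights $1,\dots,p-1$, so
$$p\nmid a_\alpha\qquad(\alpha\in\Psi^+).\tag{7.1}$$

### 7.1. A fixed point in a large class

**Lemma 7.1.** *There is $u\in N^-$, commuting with $\xi(\zeta)$, such that the conjugacy class of $h^{-2}u$ has dimension greater than $2d$.*

*Proof.* Let $\mathfrak g_\Psi$ be the centralizer of $s_0$ in $\mathfrak g_J$. The table gives the well-known decomposition of $\mathfrak g_J/\mathfrak g_\Psi$ under $\mathfrak g_\Psi$, up to dualizing tensor factors.

| $J$ | $\dim\mathfrak g_\Psi$ | number of summands | each summand |
|---|---|---|---|
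| $F_4$ | 16 | 2 | $\mathbb C^3\otimes S^2\mathbb C^3$ |
| $E_6$ | 24 | 2 | $\mathbb C^3\otimes\mathbb C^3\otimes\mathbb C^3$ |
| $E_8$ | 48 | 4 | $\mathbb C^5\otimes\Lambda^2\mathbb C^5$ |

The element $\xi(\zeta)=\rho_\Psi^\vee(\zeta)$ lies in $G_J$. On each factor $\mathbb C^p$ it has every $p$-th root of unity as an eigenvalue exactly once. So its fixed space in $\mathfrak g_J/\mathfrak g_\Psi$ has dimension $12$, $18$ or $40$ respectively. By (7.1) it fixes no root vector of $\mathfrak g_\Psi$. Hence its centralizer in $\mathfrak g_J$ has $12$, $18$ or $40$ roots.

By Kac's classification [Ka, §8.6], the centralizer of an inner automorphism of order $p$ has one of the following root systems:

- in $F_4$: $A_2+A_2$, $B_3$, $C_3$;
- in $E_6$: $3A_2$, $A_4+A_1$, $D_4$, $A_5$, $D_5$;
- in $E_8$: $2A_4$, $A_6+A_1$, $D_5+A_2$, $A_7$, $D_6$, $E_6+A_1$, $D_7$, $E_7$.

Only the first entry in each list has the required number of roots, and it arises only from the node $j$. So the centralizer of $\xi(\zeta)$ in $\mathfrak g_J$ is conjugate to $\mathfrak g_\Psi$. Let $u\in N^-$ be a regular unipotent element of the corresponding subgroup of $G_J$.

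Then $\dim Z_{G_J}(u)$ is the number of irreducible summands of $\mathfrak g_J$ under a principal $\mathfrak{sl}_2$ of $\mathfrak g_\Psi$. Write $V_k$ for the $k$-dimensional simple $\mathfrak{sl}_2$-module. The summands in the table restrict to
$$V_3\otimes(V_5\oplus V_1),\qquad V_3^{\otimes3},\qquad V_5\otimes(V_7\oplus V_3),$$
which have $4$, $7$ and $8$ irreducible summands. So $\dim Z_{G_J}(u)$ equals
$$4+2\cdot4=12,\qquad6+2\cdot7=20,\qquad8+4\cdot8=40.$$
In each case this is less than $\dim\mathfrak g_\Psi$. Hence $Z_G(h^{-2}u)=Z_{L_J}(u)$ has dimension less than $\operatorname{rank}\mathfrak g+|\Psi|=\dim\mathfrak g-2d$. ∎

### 7.2. A small highest weight module

Work over $\mathbb C(q^{1/2})$. For $\lambda\in Q$, let $M(\lambda)$ be the Verma module with highest weight $K_\mu\mapsto\mu(s)q^{(\mu,\lambda-\rho)}$. Normalize characters so that
$$\operatorname{ch}M(\lambda)=e^\lambda\prod_{\alpha\in\Phi^+}(1-e^{-\alpha})^{-1}.$$
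Let $L$ be the simple quotient of $M(\rho_\Psi)$. Modules of this kind appear in Mudrov's quantization of non-Levi conjugacy classes [M]. We compute the character by Jantzen's translation argument.

**Lemma 7.2.** $\operatorname{ch}L=e^{\rho_\Psi}\prod_{\alpha\in\Phi^+\setminus\Psi}(1-e^{-\alpha})^{-1}$.

*Proof.* We may extend scalars to an algebraic closure. By the Harish-Chandra isomorphism [DP, §18], $M(\lambda)$ and $M(\lambda')$ have the same central character exactly when the characters $s^2q^{2\lambda}$ and $s^2q^{2\lambda'}$ of $P$ are $W$-conjugate. Since $G$ is simply connected, the stabilizer of $s^2$ in $W$ is the reflection group $W_\Psi$. So the condition is $\lambda'\in W_\Psi\lambda$. Consequently
$$\operatorname{ch}L=\sum_{w\in W_\Psi}c_w\operatorname{ch}M(w\rho_\Psi),\qquad c_1=1.$$

Let $\beta$ be a simple root of $\Psi^+$. We first show that $M(s_\beta\rho_\Psi)=M(\rho_\Psi-\beta)$ embeds in $M(\rho_\Psi)$.

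By the determinant formula [DK, §1.9], the Shapovalov form of the Verma module with highest weight $\chi$ is degenerate at depth $\nu$ exactly when
$$\chi(K_\alpha)^2q^{2(\rho,\alpha)}=q^{k(\alpha,\alpha)}$$
for some $\alpha\in\Phi^+$ and $k\ge1$ with $k\alpha\le\nu$. Consider the hypersurface given by $(\alpha,k)=(\beta,1)$. At a general point of any of its components, the form is degenerate at depth $\beta$ and at no smaller depth. So there is a singular vector of depth $\beta$. The existence of such a vector is a closed condition, so it holds on the whole hypersurface. The highest weight of $M(\rho_\Psi)$ lies on this hypersurface. The resulting map of Verma modules is injective, since $U^-$ is a domain.

Now choose a $\Psi^+$-dominant $\lambda\in Q$ whose stabilizer in $W_\Psi$ is $\{1,s_\beta\}$. Let $E$ be the finite-dimensional simple module with extremal weight $\lambda-\rho_\Psi$. Let $\mathcal T$ be the exact functor that tensors with $E$ and projects to the generalized central character of $M(\lambda)$.

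For $w,w'\in W_\Psi$ we have $|w'\lambda-w\rho_\Psi|\ge|\lambda-\rho_\Psi|$, with equality only if $w'\lambda=w\lambda$. All weights of $E$ have length at most $|\lambda-\rho_\Psi|$, and extremal weights have multiplicity one. Hence
$$\operatorname{ch}\mathcal TM(w\rho_\Psi)=\operatorname{ch}M(w\lambda).$$
So $\mathcal T$ kills $M(\rho_\Psi)/M(s_\beta\rho_\Psi)$, and therefore kills its quotient $L$. This gives $\sum_wc_we^{w\lambda}=0$, that is, $c_{ws_\beta}=-c_w$.

Since $\beta$ was arbitrary, $c_w=\operatorname{sgn}(w)$. Weyl's denominator formula for $\Psi$ completes the proof. ∎

### 7.3. Comparing multiplicities

Let $L_R\subset L$ be the $U_R$-submodule generated by the highest weight vector. Its weight spaces are free of full rank over the principal ideal domain $R$. So its specialization $L_v$ is a cyclic graded $U_v$-module with the character of Lemma 7.2. The central elements $E_\alpha^\ell$ and $K_\mu^\ell$ act on it by $0$ and $\mu(h)$.

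Thus $L_v$ is a finitely generated module over $\mathbb C[F_\alpha^\ell:\alpha\in\Phi^+]\cong\mathbb C[N^-]$. By (F2), the conjugacy class attached to a point $n\in N^-$ is that of $h^{-2}n$.

Give $F_\alpha$ degree $a_\alpha$. Then $L_v$ has Hilbert series
$$\prod_{\alpha\in\Phi^+\setminus\Psi}(1-t^{a_\alpha})^{-1}.\tag{7.2}$$
So its support in $N^-$ has dimension $d$. Let $Z_1,\dots,Z_k$ be the $d$-dimensional components of the support. Let $\mathfrak p_i$ be their homogeneous prime ideals, and let $m_i$ be the length of $L_v$ at $\mathfrak p_i$.

In the grading of $\mathbb C[N^-]$ in which the coordinates have degrees $a_\alpha$, the Hilbert series of $\mathbb C[Z_i]$ has the form
$$\frac{(1-t)^{|\Psi^+|}\,g_i(t)}{\prod_{\alpha\in\Phi^+}(1-t^{a_\alpha})},\qquad g_i\in\mathbb Z[t].\tag{7.3}$$
In the grading of $L_v$ these coordinates have degrees $\ell a_\alpha$, which replaces $t$ by $t^\ell$ in (7.3). The leading coefficient of (7.2) at $t=1$ is the sum of those of the $\mathbb C[Z_i]$, weighted by the $m_i$. This gives
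$$\ell^d\prod_{\alpha\in\Psi^+}a_\alpha=\sum_{i=1}^km_i\,g_i(1).\tag{7.4}$$

Only finitely many conjugacy classes meet $h^{-2}N^-$. So one class $\mathcal O_i$ contains a dense open subset of $h^{-2}Z_i$. We need three facts about it.

**(i) $\dim\mathcal O_i\ge2d$.** This follows from the inequality $\dim(\mathcal O\cap h^{-2}N^-)\le\frac12\dim\mathcal O$, valid for every conjugacy class $\mathcal O$ [L, Proposition 1.2].

**(ii) $m_i$ is a sum of dimensions of simple $U_v$-modules with class $\mathcal O_i$.** Indeed, $m_i$ is the sum of the generic ranks over $\mathbb C[Z_i]$ of the $U_v$-modules $\mathfrak p_i^eL_v/\mathfrak p_i^{e+1}L_v$, $e\geq 0$. Each generic rank is the dimension of the fibre at a general point of $Z_i$. That fibre is a module over a fibre algebra with class $\mathcal O_i$.

**(iii) If $\dim\mathcal O_i$ is smaller than the dimension of the class of $h^{-2}u$, then $p\mid g_i(1)$.** In this case $u\notin Z_i$. So a finite graded free resolution of $\mathbb C[Z_i]$ over $\mathbb C[N^-]$ has exact fibre at $u$. Since $\xi(\zeta)$ fixes $u$, this fibre is a $\mathbb Z/p$-graded complex. Its graded Euler characteristic is zero, so the numerator of (7.3) vanishes at $t=\zeta$. Hence the $p$-th cyclotomic polynomial divides $g_i$, and $p\mid g_i(1)$.

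Suppose now that the DKP conjecture holds for $(\mathfrak g,\ell)$. By (i) there are two cases for each $i$.

- If $\dim\mathcal O_i>2d$, then $\ell^{d+1}\mid m_i$ by (ii).
- If $\dim\mathcal O_i=2d$, then $\ell^d\mid m_i$ by (ii), and $p\mid g_i(1)$ by (iii) and Lemma 7.1.

So the right side of (7.4) is divisible by $p\ell^d$. By (7.1), the left side is not. This contradiction proves Theorem B. ∎

**Example.** Take $\mathfrak g$ of type $F_4$ and $\ell=3$. Then $h=1$, $d=18$, and the class of $u$ has dimension $40$. By Theorem A, (ii) and (iii), every term of (7.4) with $\dim\mathcal O_i\ge38$ is divisible by $3^{19}$. So some $\mathcal O_i$ has dimension $36$ and $3^{18}\nmid m_i$. By (ii) and Theorem A, there is a simple module, attached to a unipotent class of dimension $36$, whose dimension is divisible by $3^{17}$ but not by $3^{18}$. Thus the constant $c_{F_4}=3$ is optimal.
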